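# Eisenstein forms and the cohomology of locally symmetric spaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be a connected reductive group over $\mathbb Q$, let $X$ be a congruence quotient of its symmetric space, and let $\mathbb E$ be the local system attached to an irreducible algebraic representation $E$. When $X$ is compact, $H(X;\mathbb E)$ is the space of harmonic forms. When it is not, the square-integrable harmonic forms compute a different group. If $X^*$ is a real equal-rank Satake compactification, they compute its intersection cohomology [Lo], [SS], [S2]; such compactifications are supplied by Saper's geometric rationality theorem [S1]. One would like to pass from there to $H(X;\mathbb E)$ itself. Saper [S3] has shown that it is assembled by iterated mapping cones from the weighted cohomology of the strata of the reductive Borel–Serre compactification $\widehat X$, and he proposes to describe it in these terms.

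The analytic approach to this problem is due to Harder [H1], [H2]. Let $P=MN$ be a parabolic $\mathbb Q$-subgroup, let $V$ be a constituent of $H(\mathfrak n;E)$, and let $\omega$ be a square-integrable harmonic form with coefficients in $V$ on the corresponding stratum of $\widehat X$. Averaging $\omega$ gives a meromorphic family of forms $\operatorname{Eis}_P(\omega,\zeta)$ on $X$, which is formally closed at $\zeta=0$. However, Eisenstein series can have poles at that point. Harder dealt with this in rank one, and further groups were treated by Schwermer [Sc] and others.

In general, Franke [F1] proved that automorphic forms compute $H(X;\mathbb E)$. His argument uses derivatives of Eisenstein series of all orders, and it yields a spectral sequence whose differentials are left undetermined. They vanish if $E$ has regular highest weight [F1, Theorem 19], [LS], and Franke [F2] computed the summand which contains the constant functions. Otherwise it has not been known in general even which square-integrable harmonic forms are exact. There are nonvanishing results of Rohlfs and Speh [RS] and of Grobner [G1], [G2], and a vanishing theorem of Mundy [Mu].

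This paper carries out Harder's construction for all $G$ and $E$. The first main result, Theorem 13 in §5, concerns the pairs $(P,V)$ that are *dominant* in the sense of §2. It asserts that $\operatorname{Eis}_P(\omega,\zeta)$ is then *always* holomorphic at $\zeta=0$, whether $\omega$ is cuspidal or residual. The values satisfy
$$d\operatorname{Eis}(\omega)=\operatorname{Eis}(\partial\omega),$$
where $\partial\omega$ is a sum of harmonic forms on the next larger strata, each given by an intertwining operator followed by a residue in one variable. Finally, these values span a finite-dimensional subcomplex of the de Rham complex whose cohomology is all of $H(X;\mathbb E)$. Thus no derivatives and no higher differentials are needed. In particular, every cohomology class has a closed and coclosed automorphic representative.

The second main result, Theorem 15 in §6, determines the exact square-integrable harmonic forms in terms of Gysin maps between compact symmetric spaces. It shows, for example, that every residual representation loses its classes of top degree. Together the two theorems give the kernel and cokernel of $IH(X^*;\mathbb E)\to H(X;\mathbb E)$.

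We use no classification of the residual spectrum and no hypothesis on $L$-functions. In their place we show that taking residues does not change the archimedean Langlands parameter. This restricts the walls that must be crossed in computing a residue to those across which harmonic forms can be transported. The discrete spectra of the Levi subgroups and the maps between them remain as input. Whether a particular residue is nonzero is an arithmetic question which we do not decide.

## 2. Basic Notions

Fix a minimal Levi $\mathbb Q$-subgroup $M_0$ and a maximal compact subgroup of $G(\mathbb A)$ in good position with respect to it. Let $K_\infty$ be the real component of the latter and $\theta$ the Cartan involution. A *Levi subgroup* will be a Levi component $M\supseteq M_0$ of a parabolic $\mathbb Q$-subgroup.

Write $M(\mathbb R)=A_M\times{}^0M(\mathbb R)$, with $A_M$ the $\mathbb Q$-split component, and let ${}^0\mathfrak m=\mathfrak k_M\oplus\mathfrak p_M$ be the Cartan decomposition. Let $\mathfrak a_M$ be the Lie algebra of $A_M\cap{}^0G(\mathbb R)$; its dimension is the *corank* of $M$. If $M\subseteq M'$, let $\mathfrak a_M^{M'}$ be the orthogonal complement of $\mathfrak a_{M'}$ in $\mathfrak a_M$. We say that $M'$ *covers* $M$ if this is a line. We identify spaces with their duals by an invariant form, and complexify without comment.

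Let $K$ be an open subgroup of $K_\infty$, put $K_M=K\cap M(\mathbb R)$, and set
$$X=G(\mathbb Q)\backslash G(\mathbb A)/A_GKK_f .$$
We pass to the limit over the compact open subgroups $K_f\subset G(\mathbb A_f)$; statements at a given level follow by taking invariants. We twist $E$ by a positive character so that $A_G$ acts trivially, which does not alter the local system.

For an $(\mathfrak m,K_M)$-module $W$ and a finite-dimensional module $V$, put
$$C_M(W,V)=\operatorname{Hom}_{K_M}(\wedge\mathfrak p_M,W\otimes V),\qquad C(W)=C_G(W,E).$$
These spaces carry operators $d$ and $d^*$ which are natural in $W$. On spaces of functions they are the exterior derivative and its formal adjoint. Both vanish if, on ${}^0\mathfrak m$, the module $W$ is unitary with the infinitesimal character of $V^*$ [BW, II.2.3, II.3.1].

Let $\Pi$ be a module of automorphic forms on $M$ and let $P$ have Levi component $M$. Denote normalized induction by $I_P(\Pi)$. For $\zeta\in\mathfrak a_{M,\mathbb C}^*$ we identify $I_P(\Pi e^\zeta)$ with $I_P(\Pi)$ as a vector space in the usual way. The Eisenstein series $\operatorname{Eis}_P(f,\zeta)$ and the intertwining operators $J_{P'|P}(\zeta)$ are meromorphic, with singularities on translates of root hyperplanes, and
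$$\operatorname{Eis}_P(f,\zeta)=\operatorname{Eis}_{P'}(J_{P'|P}(\zeta)f,\zeta),\qquad J_{P''|P}=J_{P''|P'}J_{P'|P}$$
[BL, Theorem 2.3]. If the chambers of $P$ and $P'$ are adjacent along $\mathfrak a_{M'}$, then $J_{P'|P}$ is induced from $M'$. There are no singularities at unitary square-integrable data [La], [A, Theorem 7.2].

Let $\mathcal A_E$ be the space of automorphic forms on $G(\mathbb Q)A_G\backslash G(\mathbb A)$ whose generalized infinitesimal character is that of $E^*$. We need two theorems about it.

**(A)** The inclusion of $C(\mathcal A_E)$ in the de Rham complex of $X$ is a quasi-isomorphism [F1, Theorem 18].

**(B)** The space $\mathcal A_E$ is a direct sum over cuspidal supports. These are the $G(\mathbb Q)$-classes of pairs $(M_c,\sigma)$, where $\sigma$ is a cuspidal representation of $M_c(\mathbb A)$, not necessarily unitary. Let $P$ have Levi component $M_c$ and contain the exponent of $\sigma$ in its closed chamber. Then the summand of $(M_c,\sigma)$ is spanned by the Taylor coefficients at $0$ of the functions $q(\zeta)\operatorname{Eis}_P(f,\zeta)$. Here $f$ is induced from the $\sigma$-isotypic cusp forms and $q$ is a polynomial clearing the poles [FS, Theorem 1.4].

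By Kostant's theorem [K], the irreducible constituents $V$ of $H(\mathfrak n_P;E)$ have distinct infinitesimal characters, and each occurs exactly once in $\wedge\mathfrak n_P^*\otimes E$. Define $\lambda_V\in\mathfrak a_M^*$ by requiring that $A_M$ act on $V$ by $e^{-\lambda_V-\rho_P}$. Call $(P,V)$ *dominant* if $\lambda_V$ lies in the closed chamber of $P$.

Let $\Pi_V$ be the space of automorphic forms on $M$ which have the infinitesimal character of $(V\otimes e^{\rho_P})^*$ and which, after twisting by $e^{-\lambda_V}$, are square-integrable modulo $A_M$. Two pairs $(P,V)$ are *associate* if their Levi components, together with these infinitesimal characters, are conjugate under $G(\mathbb Q)$.

Let $\Pi\subseteq\Pi_V$ be a submodule. Projection along $\mathfrak k_G$ identifies $\mathfrak a_M\oplus\mathfrak p_M\oplus\mathfrak n_P$ with $\mathfrak p_G$, and Frobenius reciprocity gives
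$$C(I_P(\Pi e^\zeta))=\operatorname{Ind}_{P(\mathbb A_f)}^{G(\mathbb A_f)}\bigl(\wedge\mathfrak a_M^*\otimes C_M(\Pi e^\zeta,\wedge\mathfrak n_P^*\otimes E)\bigr).\tag{1}$$
Let $\mathcal H_P(\Pi)$ be the subspace induced from $1\otimes C_M(\Pi,V)$, and put $\mathcal H_{P,V}=\mathcal H_P(\Pi_V)$. At each level, $\mathcal H_{P,V}$ is the finite-dimensional space of square-integrable harmonic forms with coefficients in $V$ on the strata of $\widehat X$ of type $P$ [BG], with degrees shifted by the degree of $V$.

**Lemma 1.** *For $\omega\in\mathcal H_P(\Pi)$ and $\eta\in\wedge\mathfrak a_M^*$ we have, in $C(I_P(\Pi e^\zeta))$,*
$$d(\eta\wedge\omega)=\zeta\wedge\eta\wedge\omega,\qquad d^*(\eta\wedge\omega)=-\bigl(\iota(\zeta+2\lambda_V)\eta\bigr)\wedge\omega ,$$
*where $\iota$ is contraction. The inclusion of $\mathcal H_P(\Pi)$ in $C(I_P(\Pi\otimes\mathbb C[\mathfrak a_M]))$ is a quasi-isomorphism.*

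*Proof.* This is the computation of [BW, III.3]. View cochains as $N_P$-invariant forms, so that $d=d_A+d_M+d_{\mathfrak n}$ in (1). On the summand with values in $V$, the operators $d_M$ and $d_{\mathfrak n}$ and their adjoints vanish. The form $\omega$ is constant along $A_M$, and its squared norm times the volume element grows like $e^{2\lambda_V}$. Hence $d$ and $d^*$ act as the exterior derivative on $\mathfrak a_M$ and its adjoint for the weight $e^{2\lambda_V}$.

With polynomial coefficients, this summand is the tensor product of $\mathcal H_P(\Pi)$ with the polynomial de Rham complex of $\mathfrak a_M$. Its complement is acyclic by Kostant's theorem and Wigner's lemma. ∎

## 3. Unitary Representations with Regular Infinitesimal Character

This section concerns real groups. It applies equally when they are all intersected with $G(\mathbb R)^0$.

A *parameter* is a pair $(\mathfrak h,\Lambda)$, where $\mathfrak h$ is a $\theta$-stable real Cartan subalgebra and $\Lambda\in\mathfrak h_{\mathbb C}^*$ represents the infinitesimal character of $E^*$. Thus $\Lambda$ is regular and integral. Let $\mathfrak a_1$ be the $(-1)$-eigenspace of $\theta$ in $\mathfrak h$, let $M_1$ be its centralizer, and put $\nu=\Lambda|_{\mathfrak a_1}$, which is real.

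An irreducible representation $\pi$ of $M(\mathbb R)$ *has parameter* $(\mathfrak h,\Lambda)$ if $\mathfrak h\subseteq\mathfrak m$ and $\pi$ is the Langlands quotient attached to a relative discrete series representation $\delta$ of $M_1$ with Harish-Chandra parameter $\Lambda$. This means that $\pi$ is the unique irreducible quotient of the representation induced from $\delta$ along a parabolic subgroup for which $\nu$ is weakly dominant. Every $\pi$ whose infinitesimal character lies over that of $E^*$ has a parameter, unique up to conjugacy by $K_\infty\cap M(\mathbb R)$ [V, Chapter 6].

Fix a parameter. Call a root $\gamma$ of $\mathfrak h$ in $\mathfrak g$ *positive* if $\langle\Lambda,\gamma\rangle>0$. Write $\rho(\mathfrak s)$ for half the sum of the positive roots of a subalgebra $\mathfrak s$. The root $\bar\gamma=-\theta\gamma$ agrees with $\gamma$ on $\mathfrak a_1$. Call $\gamma$ *balanced* if $\gamma$ and $\bar\gamma$ have opposite signs; the term is suggested by the balanced Kostant representatives of [HR]. For $\mathfrak m\supseteq\mathfrak h$ put $\lambda_M=\Lambda|_{\mathfrak a_M}$.

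For the rest of the section, $\pi$ has parameter $(\mathfrak h,\Lambda)$ and is unitary on ${}^0M(\mathbb R)$. The following combines Salamanca-Riba's classification [SR] with the results of Vogan and Zuckerman [VZ, Theorems 5.3, 6.16].

**Proposition 2.** *There is a $\theta$-stable parabolic subalgebra $\mathfrak q_M=\mathfrak l_M+\mathfrak u_M$ of $\mathfrak m$, containing $\mathfrak h$ and the positive root spaces, with the following properties.*

1. *The weight $\chi=\Lambda-\rho(\mathfrak m)$ is a character of $\mathfrak l_M$, unitary on $\mathfrak l_M\cap{}^0\mathfrak m$. The restriction of $\pi$ to $M(\mathbb R)^0$ is a sum of conjugates of $\pi_M^0=A_{\mathfrak q_M}(\chi)$.*
2. *The algebra $\mathfrak l_M$ has no compact simple ideal, $\mathfrak h$ is maximally split in it, and its nonimaginary roots are unbalanced.*
3. *With respect to a Cartan subalgebra of $\mathfrak l_M\cap\mathfrak k_M$, the highest weight of each $\mathfrak k_M$-type of $\pi_M^0$ is the sum of $\chi$, the weight of $\det(\mathfrak u_M\cap\mathfrak p_M)$, and a nonnegative combination of weights of $\mathfrak u_M\cap\mathfrak p_M$.*

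Compact simple ideals have been removed here by shrinking $\mathfrak q_M$, which does not change the module. The last assertion of (2) expresses that the positive roots of $\mathfrak l_M$ are compatible with an Iwasawa decomposition.

**Lemma 3.** *Put $\mu_M=\Lambda-\rho(\mathfrak l_M)$.*

1. *The weight $\mu_M$ is orthogonal to the roots of $\mathfrak l_M$, and it has the sign of $\Lambda$ on all other roots of $\mathfrak g$.*
2. *We have $\mu_M-\theta\mu_M=2\lambda_M$.*
3. *If $\gamma$ is an unbalanced root of $\mathfrak g$ not belonging to $\mathfrak l_M$, then $\langle\lambda_M,\gamma\rangle$ is nonzero and has the sign of $\gamma$.*
4. *The algebra $\mathfrak l_M$ is generated by $\mathfrak h$ and the unbalanced root spaces of $\mathfrak m$.*

*Proof.* A simple root $\gamma$ of $\mathfrak l_M$ is simple in $\mathfrak m$ and orthogonal to $\chi$, so $\langle\Lambda,\gamma^\vee\rangle=1$. Since $\Lambda$ is regular and integral, $\gamma$ is simple in $\mathfrak g$. The other simple roots of $\mathfrak g$ pair nonpositively with $\rho(\mathfrak l_M)$. This proves (1).

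Next, $\mu_M=\chi+\rho(\mathfrak u_M)$, and the second term is fixed by $\theta$. The first is both real and imaginary on $\mathfrak a_1\cap{}^0\mathfrak m$, so it vanishes there. This proves (2).

It follows that $2\langle\lambda_M,\gamma\rangle=\langle\mu_M,\gamma\rangle+\langle\mu_M,\bar\gamma\rangle$, which gives (3). By (3), the unbalanced roots of $\mathfrak m$ are exactly the nonimaginary roots of $\mathfrak l_M$. Their root spaces generate every noncompact simple ideal, whence (4). ∎

**Lemma 4.** *Let $R$ be a parabolic subgroup of $M'\supseteq M$ with Levi component $M$, and assume that $\lambda_M$ is nonnegative on the roots of $\mathfrak n_R$. Then every irreducible quotient of $\operatorname{Ind}_R^{M'}\pi$ has parameter $(\mathfrak h,\Lambda)$.*

*Proof.* Call a real parabolic subgroup $S\subseteq M'$ with Levi component $M_1$ *good* if every unbalanced root of $\mathfrak n_S$ is positive. By induction in stages, $\operatorname{Ind}_R\pi$ is a quotient of $\operatorname{Ind}_S\delta$, where $S\subseteq R$ and $\nu$ is weakly dominant for $S\cap M$. This $S$ is good by Lemma 3(3).

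Suppose that $S$ is good and that $\langle\nu,\beta\rangle<0$ for a simple root $\beta$ of $\mathfrak a_1$ in $\mathfrak n_S$. A positive unbalanced root pairs positively with $\nu$. Hence all roots of the centralizer $M_\beta$ of $\ker\beta$ are balanced.

By Speh and Vogan [SV, Theorem 1.1], a representation induced from $\delta$ can be reducible only if there is a root with $\langle\Lambda,\gamma\rangle>0>\langle\Lambda,\theta\gamma\rangle$. Such a root is unbalanced. Thus the two representations of $M_\beta$ induced from $\delta$ are irreducible, and they are isomorphic because they have the same character.

We may therefore move $S$ across the wall of $\beta$ without changing $\operatorname{Ind}_S\delta$. The new subgroup is good, and fewer of its roots are negative on $\nu$. After finitely many steps $\nu$ is weakly dominant. ∎

For $P$ with Levi component $M$, let $\mathfrak n_P^+$ be the sum of the positive root spaces in $\mathfrak n_P$. Let $v_G$ be a highest weight vector of $E^*$. Then
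$$v_P=\det\mathfrak n_P^+\otimes v_G\in\wedge\mathfrak n_P\otimes E^*$$
has weight $\Lambda-\rho(\mathfrak m)+\rho_P$. It is the highest weight vector of $V_P^*$ for a constituent $V_P$ of $H(\mathfrak n_P;E)$, and $\lambda_{V_P}=\lambda_M$.

Let $Q\supseteq P$ have Levi component $M'$, and put $R=P\cap M'$. Then $V_P^*\subseteq\wedge\mathfrak n_R\otimes V_Q^*$. Set
$$Y=\wedge(\mathfrak a_M^{M'}\oplus\mathfrak p_M\oplus\mathfrak n_R)\otimes V_Q^*,$$
so that $C_{M'}(\operatorname{Ind}_R(\pi e^\zeta),V_Q)=\operatorname{Hom}_{K_M}(Y,\pi)$. The next estimate is modeled on the computation of cohomology in [VZ].

**Lemma 5.** *Let $x\in i(\mathfrak h\cap\mathfrak k_M)$ be central in $\mathfrak l_M$ and nonnegative on the positive roots of $\mathfrak m'$. Let $Y_{\rm top}$ be the eigenspace of its largest eigenvalue on $Y$. If a $\mathfrak k_M$-map from a submodule $Y'\subseteq Y$ to $\pi_M^0$ vanishes on $Y'\cap Y_{\rm top}$, then it is zero.*

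*Proof.* The trace of $x$ on $\mathfrak n_R$ is zero, so its largest eigenvalue on $\wedge\mathfrak n_R$ is $(\rho(\mathfrak m')-\rho(\mathfrak m))(x)$. On $V_Q^*$ the largest eigenvalue is $(\Lambda-\rho(\mathfrak m'))(x)$. On $Y$ it is therefore
$$t=\chi(x)+\operatorname{tr}(x\mid\mathfrak u_M\cap\mathfrak p_M).$$
By Proposition 2(3), $x$ has an eigenvalue at least $t$ on every nonzero $\mathfrak k_M$-submodule of $\pi_M^0$. Apply this to the image of the map. ∎

**Corollary 6.** *If all roots of $\mathfrak n_R$ are balanced, then*
$$C_{M'}(\operatorname{Ind}_R(\pi e^\zeta),V_Q)=\wedge(\mathfrak a_M^{M'})^*\otimes C_M(\pi,V_P).$$

*Proof.* Let $x$ correspond to $\mu_M+\theta\mu_M$. On the roots of $\mathfrak m$ it agrees with $2\mu_M$. If $\gamma$ is a root of $\mathfrak n_R$, then $\gamma$ and $\theta\gamma$ have the same sign, so $\gamma(x)$ is nonzero with that sign. Thus Lemma 5 applies, and the centralizer of $x$ in $\mathfrak m'$ is $\mathfrak l_M$.

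The top eigenspace of $x$ in $V_Q^*$ is an irreducible $\mathfrak l_M$-module whose highest weight is orthogonal to the roots of $\mathfrak l_M$, so it is a line. The top eigenspace in $\wedge\mathfrak n_R\otimes V_Q^*$ is consequently $\mathbb Cv_P$. Hence every map $Y\to\pi_M^0$ vanishes on the summand of $Y$ defined by the complement of $V_P^*$. That summand is stable under $K_\infty\cap M(\mathbb R)$, so the same holds for the conjugates of $\pi_M^0$. ∎

## 4. Constant Terms and Residues

Fix a cuspidal support $(M_c,\sigma)$ occurring in $\mathcal A_E$ and a parameter $(\mathfrak h,\Lambda)$ of $\sigma_\infty$. Levi and parabolic subgroups are now assumed to contain $M_c$.

Let $\mathcal A_M$ be the space of $A_G$-invariant automorphic forms on $M$ with cuspidal support $(M_c,\sigma)$. Let $\Pi_M\subseteq\mathcal A_M$ consist of the forms which transform under $A_M$ by $e^{\lambda_M}$ and are square-integrable modulo $A_M$ after untwisting. It is a semisimple module. Call $M$ *relevant* if $\Pi_M\ne0$. Call a parabolic subgroup with Levi component $M$ *dominant* if its closed chamber contains $\lambda_M$. For each relevant $M$ choose a dominant $P_M$.

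Regularity of $\Lambda$ has the following consequence.

**(R)** If $g\in G(\mathbb Q)$ carries $(M_c,\sigma)$ to a pair in $M$ which determines the same infinitesimal character of $\mathfrak m$, then $g\in M(\mathbb Q)$.

Indeed, for some $m\in M(\mathbb C)$ the element $mg$ fixes $(\mathfrak h_{\mathbb C},\Lambda)$, and so it lies in the corresponding maximal torus.

For $Q$ with Levi component $M'$ and $\phi\in\mathcal A_G$, let $c_Q\phi$ be the component in $I_Q(\mathcal A_{M'})$ of the constant term of $\phi$. These maps are equivariant and transitive. Every other component of a constant term is conjugate to one of them.

By (R), the projection defining $c_Q$ is effected by the center of $U(\mathfrak m')$. It extends holomorphically to the supports $(M_c,\sigma e^\zeta)$ for small $\zeta$, and so it commutes with taking Laurent coefficients.

The constant term of $\operatorname{Eis}_P(f,\zeta)$ along $Q$ is a sum over $Q(\mathbb Q)\backslash G(\mathbb Q)/P(\mathbb Q)$. The term indexed by $w$ is obtained from the constant term of $f$ along $M\cap w^{-1}Qw$ by an intertwining operator and an Eisenstein series of $M'$ [BL, §6]. Its cuspidal supports are translates of $(M_c,\sigma e^\zeta)$ by $wM(\mathbb Q)$. By (R), only the trivial double coset and the component $c_{Q\cap M}f$ contribute to $c_Q$. Thus for $f\in I_P(\Pi_M)$,
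$$c_Q\operatorname{Eis}_P(f,\zeta)=\begin{cases}0&\text{if }c_{Q\cap M}\Pi_M=0,\\ J_{Q|P}(\zeta)f&\text{if }M'=M.\end{cases}\tag{2}$$

Langlands's criterion for square-integrability [MW, I.4.11] takes the following form.

**(L)** A form $\phi\in\mathcal A_M$ lies in $\Pi_M\otimes\mathbb C[\mathfrak a_M]$ if and only if $\langle\Lambda-\lambda_M,v\rangle<0$ whenever $v\in\mathfrak a_{M_c}$ defines a proper parabolic subgroup $R$ of $M$ with $c_R\phi\neq0$. It suffices to test the maximal $R$.

**Proposition 7.**

1. *The archimedean component of every irreducible constituent of every $\Pi_M$ has parameter $(\mathfrak h,\Lambda)$.*
2. *Let $M'$ cover $M$. Let $R\subset M'$ be a parabolic subgroup with Levi component $M$ whose simple root $\alpha$ satisfies $\langle\lambda_M,\alpha\rangle\geq0$. For $f\in I_R(\Pi_M)$, the series $\operatorname{Eis}_R(f,z\alpha)$ on $M'$ has at most a simple pole at $z=0$, and none if $\lambda_M=\lambda_{M'}$. Its residue defines an equivariant map*
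$$\operatorname{Res}\colon I_R(\Pi_M)\to\Pi_{M'}.$$
3. *If $G\neq M_c$, the images of these maps with $M'=G$ span $\Pi_G$.*
4. *Let $\mathcal F_p\subseteq\mathcal A_G$ be the common kernel of the $c_{P_M}$ for $M$ relevant of corank greater than $p$. Then $\mathcal F_{-1}=0$, and the maps $c_{P_M}$ induce isomorphisms*
$$\mathcal F_p/\mathcal F_{p-1}\cong\bigoplus_{\operatorname{corank}M=p}I_{P_M}(\Pi_M\otimes\mathbb C[\mathfrak a_M]).$$

The quotients in (4) are those of Franke's filtration [F1, Theorem 14]; the point is that they can be ordered by corank.

The proof occupies the rest of this section. There is nothing to prove if $G=M_c$. By induction on $\dim G$ we may assume (1) for $M\neq G$ and (2) for $M'\neq G$.

**Lemma 8.** *Let $M$ and $M'$ be relevant with $M\not\subseteq M'$, and let $Q$ be dominant with Levi component $M'$. Then $c_{Q\cap M}\Pi_M=0$.*

*Proof.* Let $v$ lie in the open chamber of $Q$. It defines the proper parabolic subgroup $Q\cap M$ of $M$. By (L) it suffices to show that $\langle\Lambda-\lambda_M,v\rangle\geq0$.

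If $M=G$, this number is $\langle\lambda_{M'},v\rangle$, the inner product of two vectors in one closed chamber, and so it is nonnegative.

Otherwise $M$ and $M'$ are both proper, so Lemma 3 applies to both. The number is then $\langle\rho(\mathfrak l_M),v\rangle$. Let $\gamma$ be a positive root of $\mathfrak l_M$ with $\langle\gamma,v\rangle\neq0$. It is nonimaginary, hence unbalanced, and it is not a root of $\mathfrak m'$. Thus $\langle\lambda_{M'},\gamma\rangle>0$ by Lemma 3(3). Since $Q$ is dominant, $\gamma$ occurs in $\mathfrak n_Q$, and $\langle\gamma,v\rangle>0$. ∎

The next lemma is a form of the argument with leading exponents in [F1, §6]. In its proof $\lambda_Q$ stands for $\lambda_{M'}$, where $M'$ is the Levi component of $Q$.

**Lemma 9.** *Let $\phi\in\mathcal A_G$. If $c_Q\phi=0$ for every dominant $Q\ne G$ with relevant Levi component, then $\phi\in\Pi_G$.*

*Proof.* Assume $\phi\neq0$. Among the dominant $Q$ with $c_Q\phi\neq0$, which include $G$, choose one with $|\lambda_Q|$ maximal and, subject to this, with $Q$ minimal. We claim that $c_Q\phi$ is induced from $\Pi_{M'}\otimes\mathbb C[\mathfrak a_{M'}]$. It will follow that $M'$ is relevant, hence that $Q=G$ and $\phi\in\Pi_G$.

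If the claim fails, (L) gives a maximal proper parabolic subgroup $R\subset Q$ with
$$c_R\phi\neq0,\qquad \lambda_R=\lambda_Q+a\beta,\qquad a\geq0,$$
where $\beta$ is the simple root of $R\cap M'$. If $a=0$, then $R$ is dominant, contrary to minimality.

If $a>0$, then $\lambda_Q$ lies in the closed chamber of $R$ but is not the point of that chamber nearest to $\lambda_R$. The nearest point is the orthogonal projection of $\lambda_R$ onto the span of a face, so it equals $\lambda_{Q'}$ for a dominant $Q'\supseteq R$. Then $c_{Q'}\phi\neq0$ by transitivity, and $|\lambda_{Q'}|>|\lambda_Q|$ by Pythagoras. This contradicts maximality. ∎

*Proof of Proposition 7(2).* We may assume $M'=G$ and $M$ relevant. If $\lambda_M=0$, the datum is unitary and there is no pole. Otherwise $R$ is the only dominant subgroup with Levi component $M$.

Let $\phi_k$ be the coefficient of $z^{-k}$. By (2) and Lemma 8, each $\phi_k$ with $k\geq1$ satisfies the hypothesis of Lemma 9, so it lies in $\Pi_G$. Subtract from the Casimir operator its eigenvalue on $E^*$. The resulting operator kills $\Pi_G$ and multiplies the series by $2\langle\lambda_M,\alpha\rangle z+|\alpha|^2z^2$. If the pole had order $k\geq2$, this operator would send $\phi_{k-1}$ to $2\langle\lambda_M,\alpha\rangle\phi_k\neq0$, which is impossible. ∎

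Let $P$ be dominant with Levi component $M$, and let $M'$ cover $M$. Let $\alpha$ be the simple root of $P\cap M'$, and write
$$\zeta=\zeta'+z_{M'}(\zeta)\alpha,\qquad \zeta'\in\mathfrak a_{M',\mathbb C}^*.$$
Given $Q$ with Levi component $M'$, put $P'=(P\cap M')N_Q$. We also write $\operatorname{Res}$ for the induced map $I_{P'}(\Pi_M)\to I_Q(\Pi_{M'})$.

**Lemma 10.** *For $f\in I_P(\Pi_M)$, the only singularities of $\operatorname{Eis}_P(f,\zeta)$ near $0$ are at most simple poles along the hyperplanes $z_{M'}=0$, where $M'$ is relevant and covers $M$. The restriction of $z_{M'}\operatorname{Eis}_P(f,\zeta)$ to such a hyperplane is*
$$\operatorname{Eis}_Q(\operatorname{Res}J_{P'|P}(\zeta')f,\zeta').$$

*Proof.* Every root hyperplane through $0$ has the form $z_{M'}=0$ for some $M'$ covering $M$. It does not separate $P$ from $P'$, so $J_{P'|P}$ is regular at its generic point. By the functional equation we may replace $P$ by $P'$.

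When $\operatorname{Re}\zeta'$ is deep in the chamber of $Q$, the series $\operatorname{Eis}_{P'}$ is the convergent Eisenstein series along $Q$ of the series in Proposition 7(2). In that region the pole is at most simple and the residue is as stated; in particular it is zero if $M'$ is not relevant. Both assertions continue analytically along the hyperplane. ∎

*End of the proof of Proposition 7.* For relevant $M\neq G$, let $q_M$ be the product of the linear forms $z_{M'}$ in Lemma 10. Then $q_M\operatorname{Eis}_{P_M}(f,\cdot)$ is holomorphic at $0$.

Identify $\mathbb C[\mathfrak a_M]$ with the distributions $D$ supported at $\zeta=0$, by $D\mapsto D(e^\zeta)$. Choose a distribution $D'$, depending linearly on $D$, such that $D'(q_MF)=D(F)$ for all power series $F$. Define linear maps
$$s_M\colon I_{P_M}(\Pi_M\otimes\mathbb C[\mathfrak a_M])\to\mathcal A_G,\qquad s_M(f\otimes D)=D'\bigl(q_M\operatorname{Eis}_{P_M}(f,\cdot)\bigr),$$
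and let $s_G$ be the inclusion of $\Pi_G$. By (2) and Lemma 8,
$$c_{P_M}s_M=\operatorname{id},\qquad c_{P_{M'}}s_M=0\quad\text{unless }M\subseteq M'.\tag{3}$$
In particular, the images of the $s_M$ are linearly independent.

Let $\mathcal R\subseteq\Pi_G$ be the span of the residues. Let $\mathcal B$ be the sum of $\mathcal R$ and the images of the $s_M$ for $M\neq G$. Let $F_M(f)$ be the Taylor series of $q_M\operatorname{Eis}_{P_M}(f,\cdot)$ with its coefficients reduced modulo $\mathcal B$. We show by induction on the corank that $F_M(f)=0$.

Restrict $F_M(f)$ to a hyperplane $z_{M'}=0$. If $M'=G$, the result is zero by the definition of $\mathcal R$. Otherwise apply Lemma 10 with $Q=P_{M'}$. After multiplication by a nonzero holomorphic germ, the restriction is a combination of series $F_{M'}(f')$ with holomorphic coefficients, so it is again zero. Therefore $F_M(f)=q_MF$ for a power series $F$. For every $D$, the element $D(F)$ is the class of $s_M(f\otimes D)$, which vanishes. Thus $F=0$.

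Taking $M=M_c$ and using (B), we find that $\mathcal A_G=\mathcal B$. Linear independence now gives $\mathcal R=\Pi_G$, which is part (3). Part (1) for $G$ follows by Lemma 4. Finally, $\mathcal A_G$ is the direct sum of the images of the $s_M$, and the relations (3) show that $\mathcal F_p$ is the sum of those with corank at most $p$. This proves part (4). ∎

## 5. The Complex of Eisenstein Forms

Keep the notation of §4, and write $\mathcal H_P=\mathcal H_P(\Pi_M)$ for any $P$ with Levi component $M$. The constituent of $H(\mathfrak n_P;E)$ involved is $V_P$.

If $P\subseteq Q$, then $V_P\subseteq\wedge\mathfrak n_{P\cap M'}^*\otimes V_Q$. Hence $\wedge\mathfrak a_M^*\otimes\mathcal H_P$ lies in the subspace induced from
$$\wedge\mathfrak a_{M'}^*\otimes C_{M'}(I_{P\cap M'}(\Pi_Me^\zeta),V_Q).$$
An operator induced from $M'$ acts only on the second factor. Its effect on these forms can therefore be computed in $M'$, with $V_Q$ in place of $E$.

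**Lemma 11.** *Let $M\subseteq M'$ be relevant. Let $P$ and $Q$ be dominant with these Levi components, and put $P'=(P\cap M')N_Q$. Then $J=J_{P'|P}(\zeta)$ is holomorphic at $0$ and maps $\mathcal H_P$ to $\mathcal H_{P'}$. Moreover*
$$J(\eta\wedge\omega)=\eta\wedge J\omega\qquad(\eta\in\wedge\mathfrak a_M^*,\ \omega\in\mathcal H_P).$$

*Proof.* Factor $J$ along a minimal gallery from $P$ to $P'$. Each factor is induced from an operator $J_{\bar R|R}(z\beta)$ of a Levi subgroup $M''$ covering $M$. Here $R=P\cap M''$ has simple root $\beta$, and $\bar R$ is its opposite.

A root $\gamma$ of $\mathfrak n_R$ occurs in $\mathfrak n_P$, while $-\gamma$ occurs in $\mathfrak n_Q$. Thus
$$\langle\lambda_M,\gamma\rangle\geq0\geq\langle\lambda_{M'},\gamma\rangle .$$
By Proposition 7(1), Lemma 3(3) applies to both $M$ and $M'$. It shows that $\gamma$ is balanced.

Suppose that the factor has a pole at $z=0$. By (2), so does the Eisenstein series on $M''$. Then $M''$ is relevant and $\lambda_M\neq\lambda_{M''}$. A root of $\mathfrak l_{M''}$ outside $\mathfrak m$ would be nonimaginary and hence unbalanced, so $\mathfrak l_{M''}\subseteq\mathfrak m$. It follows that $\mu_{M''}$ restricts to $\lambda_M$ on $\mathfrak a_M$. By Lemma 3(2) it restricts to $\lambda_{M''}$, a contradiction.

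Now compute in $M''$. By Corollary 6, the full cochain complexes of the source and the target both have the form $\mathcal H\oplus\beta\wedge\mathcal H$. By Lemma 1, for generic $z$ the first summand is exactly the image of $d^*$. The factor commutes with $d^*$, so it preserves this summand. It also commutes with $d=z\beta\wedge$, and hence with $\beta\wedge$. These identities persist for all small $z$ by continuity. ∎

**Lemma 12.** *In the notation of Lemma 10, let $\omega\in\mathcal H_{P'}$ and put $r(\omega)=\operatorname{Res}(\alpha\wedge\omega)$. Then $r(\omega)\in\mathcal H_Q$, and*
$$\operatorname{Res}(\omega)=0,\qquad\operatorname{Res}(\xi\wedge\omega)=z_{M'}(\xi)\,r(\omega)\quad(\xi\in\mathfrak a_M^*).$$

*Proof.* Compute in $M'$. There the target is $C_{M'}(\Pi_{M'},V_Q)$, from which $\mathcal H_Q$ is induced, and $d^*$ vanishes on it by unitarity. We may assume $\langle\lambda_M,\alpha\rangle>0$, since otherwise $\operatorname{Res}=0$. By Lemma 1,
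$$-2\langle\lambda_M,\alpha\rangle\operatorname{Res}(\omega)=\operatorname{Res}d^*(\alpha\wedge\omega)=d^*\operatorname{Res}(\alpha\wedge\omega)=0 .$$
The last formula follows because $\operatorname{Res}$ commutes with multiplication by $\mathfrak a_{M'}^*$. ∎

For $\omega\in\mathcal H_{P_M}$ define
$$\partial\omega=\sum_{M'}r\bigl(J_{P'|P_M}(0)\,\omega\bigr)\in\bigoplus_{M'}\mathcal H_{P_{M'}},$$
where $M'$ runs over the relevant Levi subgroups covering $M$, and $P'=(P_M\cap M')N_{P_{M'}}$.

Let $\mathcal H_p$ be the direct sum of the $\mathcal H_{P_M}$ over all cuspidal supports and all relevant $M$ of corank $p$. Decomposing each $\Pi_V$ by cuspidal support and using (R), we see that
$$\mathcal H_p\cong\bigoplus\mathcal H_{P,V},$$
with one dominant pair from each association class of corank $p$. The operator $\partial$ maps $\mathcal H_p$ to $\mathcal H_{p-1}$ and raises the degree of forms by one.

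**Theorem 13.** *Let $G$ be any connected reductive $\mathbb Q$-group and $E$ any irreducible algebraic representation.*

1. *If $(P,V)$ is dominant and $\omega\in\mathcal H_{P,V}$, then $\operatorname{Eis}_P(\omega,\zeta)$ is holomorphic at $\zeta=0$. Its value $\operatorname{Eis}(\omega)$ is a coclosed form on $X$. The space of these values depends only on the association class of $(P,V)$.*
2. *We have $d\operatorname{Eis}(\omega)=\operatorname{Eis}(\partial\omega)$.*
3. *We have $\partial^2=0$, and $\operatorname{Eis}$ is an injective $G(\mathbb A_f)$-equivariant quasi-isomorphism from $(\bigoplus_p\mathcal H_p,\partial)$ to the de Rham complex of $X$. Consequently*
$$H(X;\mathbb E)=\bigoplus_{p\geq0}H_p,\qquad H_p\cong\frac{\ker(\partial\colon\mathcal H_p\to\mathcal H_{p-1})}{\partial\mathcal H_{p+1}}.$$

*Proof.* We may fix the cuspidal support. By Lemma 10, the poles of $\operatorname{Eis}_P(\omega,\zeta)$ near $0$ are at most simple. By Lemmas 11 and 12, applied with $Q$ dominant, the residue along each polar hyperplane vanishes identically. Hence the family is holomorphic at $0$.

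It is coclosed because $d^*\omega=0$ for all $\zeta$. Independence of the dominant $P$ follows from the functional equation and Lemma 11 with $M'=M$. The action of $G(\mathbb A_f)$ on (1) preserves $\mathcal H_P$ and is holomorphic in $\zeta$, so evaluation at $0$ is equivariant.

For (2), take $P=P_M$. For each relevant $M'$ covering $M$ put
$$\Phi_{M'}(\zeta)=\operatorname{Eis}_{P_{M'}}\bigl(r(J_{P'|P}(\zeta')\omega),\zeta'\bigr).$$
This is holomorphic at $0$ by Lemma 11 and part (1). By Lemmas 10, 11 and 12, for $\xi\in\mathfrak a_{M,\mathbb C}^*$ we can write
$$\operatorname{Eis}_P(\xi\wedge\omega,\zeta)=\sum_{M'}\frac{z_{M'}(\xi)}{z_{M'}(\zeta)}\,\Phi_{M'}(\zeta)+\Psi(\xi,\zeta),$$
where $\Psi$ is linear in $\xi$ and holomorphic at $\zeta=0$. Set $\xi=\zeta$. Lemma 1 gives
$$d\operatorname{Eis}_P(\omega,\zeta)=\sum_{M'}\Phi_{M'}(\zeta)+\Psi(\zeta,\zeta),$$
and (2) follows on setting $\zeta=0$.

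For (3), let $M$ have corank $p$ and let $\omega\in\mathcal H_{P_M}$. By formula (2) and Lemma 8, $\operatorname{Eis}(\omega)$ lies in $C(\mathcal F_p)$. Under Proposition 7(4), its image in $C(\mathcal F_p/\mathcal F_{p-1})$ is $\omega$ itself. Thus $\operatorname{Eis}$ is injective, and so $\partial^2=0$.

Filter $\bigoplus\mathcal H_p$ by the subcomplexes $\bigoplus_{j\leq p}\mathcal H_j$. Then $\operatorname{Eis}$ is a map of finitely filtered complexes to $C(\mathcal A_G)$. By Lemma 1 it is a quasi-isomorphism on each graded piece, and therefore it is a quasi-isomorphism. Sum over the cuspidal supports and apply (A). ∎

**Corollary 14.** *Every class in $H(X;\mathbb E)$ is represented by a closed and coclosed form which is a finite sum of values $\operatorname{Eis}(\omega)$. Such a form is exact if and only if it is the differential of another such sum. The spectral sequence of the filtration $\mathcal F_p$ has $d_1=\partial$ and degenerates at $E_2$.*

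## 6. Square-integrable Classes and Satake Compactifications

The space $\mathcal H_0$ consists of the square-integrable harmonic forms on $X$. By Theorem 13, the exact ones form the subspace $\partial\mathcal H_1$, which we now compute. In this section $K$ is connected; the general case follows by taking invariants.

Let $M$ be relevant of corank one for some cuspidal support, and put $P=P_M$. As a $(\mathfrak g,K)$-module, $I_P(\Pi_M)$ is a sum of images of modules
$$I=\operatorname{Ind}_{P(\mathbb R)^0}^{G(\mathbb R)^0}\pi_M^0,$$
where $(\mathfrak h,\Lambda)$ runs over its conjugates under $K_\infty\cap M(\mathbb R)$. Call a nonzero image of such a module under $\operatorname{Res}$ an *elementary residue*. By Proposition 7(3), the elementary residues span the residual spectrum in $\mathcal A_E$.

By Lemmas 4 and 3(4), an elementary residue has the form $\pi_G^0\otimes U$ with $U$ finite-dimensional. Here $\pi_G^0$ is attached to the same parameter as $\pi_M^0$, and $\mathfrak l_M\subseteq\mathfrak l_G$. Drop the subscript $G$ from $\mathfrak q$, $\mathfrak l$, $\mathfrak u$, $\mathfrak k$ and $\mathfrak p$, and put
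$$\Omega=\bigl(\wedge(\mathfrak l\cap\mathfrak p)^*\bigr)^{\mathfrak l\cap\mathfrak k},\qquad s=\dim(\mathfrak u\cap\mathfrak p).$$
Then $\Omega$ is the cohomology ring of a compact symmetric space, and $C(\pi_G^0)\cong\Omega[-s]$ by [VZ, Theorem 5.5].

Let $\mathcal I\subset\Omega$ be the ideal of forms which restrict to zero on $\mathfrak l\cap\mathfrak p_M$. By Poincaré duality, its annihilator $\operatorname{Ann}\mathcal I$ is the image of the Gysin map from the symmetric subspace with this tangent space.

**Theorem 15.** *The kernel of $\mathcal H_0\to H(X;\mathbb E)$ is the sum, over all elementary residues $\pi_G^0\otimes U$, of the subspaces $(\operatorname{Ann}\mathcal I)[-s]\otimes U$.*

*Proof.* Let $\varphi\colon I\to\pi_G^0\otimes U$ be the surjection. Use the notation of Lemma 5 with $M'=G$, so that $Y=\wedge\mathfrak p\otimes E^*$. The cochains $\alpha\wedge\omega$ in $C(I)$ are the $\mathfrak k_M$-maps to $\pi_M^0$ from
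$$Y'=\mathfrak a_M\otimes\wedge\mathfrak p_M\otimes V_P^*,$$
extended by zero on the orthogonal complement. We must find their image under $\varphi$.

Let $T\colon\pi_G^0\otimes U\to\pi_M^0$ be the adjoint of the $K$-map $\varphi$, followed by evaluation at the identity. Since $\varphi$ is surjective, $T$ is nonzero on every nonzero $K$-submodule. By Frobenius reciprocity, a cochain $\psi\in\operatorname{Hom}_K(Y,\pi_G^0\otimes U)$ is orthogonal to the image in question exactly when $T\psi$ vanishes on $Y'$.

Apply Lemma 5 with $x$ corresponding to $\mu_G$. It is fixed by $\theta$ because $\lambda_G=0$, and it is central in $\mathfrak l\supseteq\mathfrak l_M$. We have
$$Y_{\rm top}=\wedge(\mathfrak l\cap\mathfrak p)\otimes\det(\mathfrak u\cap\mathfrak p)\otimes v_G.$$
The isomorphism of [VZ] is given by restriction to this space, and it preserves inner products up to a scalar. On $Y_{\rm top}$ we have $\psi=v'\otimes\psi_{\mathfrak l}$, where $v'$ is the highest weight vector of the lowest $K$-type of $\pi_G^0$ and $\psi_{\mathfrak l}\in\Omega\otimes U$.

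If $\psi\neq0$, then $T\psi\neq0$, so $T\psi$ is nonzero on $Y_{\rm top}$ by Lemma 5. Hence $u\mapsto T(v'\otimes u)$ is injective. By the same lemma, $T\psi$ vanishes on $Y'$ if and only if $\psi_{\mathfrak l}$ vanishes on $Y'\cap Y_{\rm top}$.

The roots of $\mathfrak l\cap\mathfrak n_P$ are nonimaginary, hence unbalanced, and so they are positive by Lemma 3(3). Thus $\mathfrak n_P^+=\mathfrak q\cap\mathfrak n_P$. The line $\mathbb Cv_P$ is therefore stable under $\mathfrak l\cap\mathfrak m$, and it is the whole top eigenspace of $x$ in $V_P^*$. Consequently $Y'\cap Y_{\rm top}$ corresponds to the subspace
$$\wedge(\mathfrak l\cap\mathfrak p_M)\otimes\det\bigl(\mathfrak a_M\oplus(\mathfrak l\cap\mathfrak n_P)\bigr)\subseteq\wedge(\mathfrak l\cap\mathfrak p).$$
The second factor is the determinant of the orthogonal complement of $\mathfrak l\cap\mathfrak p_M$. So $\psi_{\mathfrak l}$ vanishes on this subspace exactly when its Hodge star lies in $\mathcal I\otimes U$. The orthogonal complement of the space of such $\psi_{\mathfrak l}$ is $\operatorname{Ann}\mathcal I\otimes U$. ∎

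**Corollary 16.** *The harmonic forms of top degree belonging to any irreducible $(\mathfrak g,K)$-submodule of the residual spectrum are exact. At any level, $\mathcal H_0\to H(X;\mathbb E)$ is injective if and only if all square-integrable harmonic forms are cuspidal.*

*Proof.* The ideal $\mathcal I$ lies in positive degrees, so its annihilator contains the top class of $\Omega$. The elementary residues span the residual spectrum, and the cuspidal summands do not meet $\partial\mathcal H_1$. ∎

**Corollary 17.** *Let $G$ be semisimple, and let $X^*$ arise from a geometrically rational real equal-rank Satake compactification, for example the Baily–Borel compactification. Then there is an exact sequence*
$$0\to\partial\mathcal H_1\to IH(X^*;\mathbb E)\to H(X;\mathbb E)\to\bigoplus_{p\geq1}H_p\to0 .$$
*The first term is given by Theorem 15, and the last map has a $G(\mathbb A_f)$-equivariant splitting.*

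*Proof.* By [Lo], [SS] and [S2], middle perversity intersection cohomology is isomorphic to $L^2$-cohomology, compatibly with restriction to $X$. Being finite-dimensional at each level, the latter equals $\mathcal H_0$. Apply Theorem 13. ∎

**Remarks 18.**

1. Since $\mathfrak l\cap\mathfrak p_M\neq\mathfrak l\cap\mathfrak p$, the ideal $\operatorname{Ann}\mathcal I$ vanishes in degree zero. This recovers the theorem of Rohlfs and Speh [RS] that residual classes of lowest degree survive.

2. The inner cohomology, that is, the image of $H_c(X;\mathbb E)$ in $H(X;\mathbb E)$, is also determined. Let $Z(E)$ be the kernel in Theorem 15. Harmonic projection $H_c(X;\mathbb E)\to\mathcal H_0$ is the transpose of the map $\mathcal H_0\to H(X;\mathbb E^*)$ for the dual coefficients, so its image is $Z(E^*)^\perp$. It does not change the class in $H(X;\mathbb E)$. Thus the inner cohomology is
$$Z(E^*)^\perp/\bigl(Z(E)\cap Z(E^*)^\perp\bigr)\subseteq H_0.$$
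In particular, $\bigoplus_{p\geq1}H_p$ injects into the cohomology of the Borel–Serre boundary.

**Examples 19.**

1. Let $G=\mathrm{SL}_2$ and $E=\mathbb C$, and take $\omega=dx$ at one cusp. The series $\sum\gamma^*(y^zdx)$ is holomorphic at $z=0$, although the spherical Eisenstein series in the same induced representation has a pole there. Its differential is a nonzero multiple of the area form. The kernel of $\partial$ on $\mathcal H_1$ is the classical Eisenstein cohomology, whose dimension is one less than the number of cusps.

2. Let $G$ be the special orthogonal group of a rational form of signature $(2,n)$. Consider an elementary residue for which the semisimple part of $\mathfrak l$ is a standard $\mathfrak{so}(2,m)$ with $m\geq3$. Then $\Omega$ is the cohomology ring of a quadric of complex dimension $m$. If $P$ stabilizes an isotropic line, $\mathfrak l\cap\mathfrak p_M$ is totally real of dimension $m-1$, and $\operatorname{Ann}\mathcal I=\Omega^{2m}$. If $P$ stabilizes an isotropic plane, $\mathfrak l\cap\mathfrak p_M$ is a complex line, and $\operatorname{Ann}\mathcal I=\Omega^{2m-2}\oplus\Omega^{2m}$.

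3. For $\mathrm{Sp}_4(\mathbb Z)$ and $E=\mathbb C$, take the cuspidal support of the constant functions. Then $\mathcal H_2$ has one generator, of degree $4$. The space $\mathcal H_1$ has generators of degrees $3,5,5$, and $\mathcal H_0$ has generators of degrees $0,2,4,6$. By the first example, $\partial$ is injective on $\mathcal H_2$. By the second, with $m=n=3$, its image in $\mathcal H_0$ consists of the degrees $4$ and $6$. What remains is one class in each of the degrees $0$ and $2$, in agreement with the known cohomology of this group.
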